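\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\def\B{\mathcal B}
\def\C{\mathcal C}
\def\I{\mathcal I}
\def\M{\mathcal M}
\def\A{\mathcal A}
\def\eps{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the finiteness of isospectral sets of algebraic ovals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{billiard, caustic, algebraic curve, branch, length spectrum,
Dirichlet spectrum, Marvizi--Melrose invariants}

\begin{document}

\begin{abstract}
We prove that, up to isometry, only finitely many convex ovals of nonsingular real
algebraic curves of a given degree have a given Dirichlet spectrum, a given length
spectrum or a given marked length spectrum. The result extends to all singular curves
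that avoid two explicit kinds of singular branches. No symmetry is assumed, and the ovals
need not be close to an ellipse. The proof uses only the perimeter and the
Marvizi--Melrose invariants. We show that these invariants prevent a certain flat cylinder
in the complexified mirror from collapsing, and that this forces every complex isospectral
family containing an oval to be trivial.
\end{abstract}

\maketitle

\section*{Introduction}
Let $\Gamma$ be an \emph{oval} of the Euclidean plane, that is, a smooth simple closed
curve with positive curvature. We regard $\Gamma$ as a mirror. We call it \emph{algebraic
of degree $d$} if it is real analytic and if its Zariski closure $\C$ in the complex
projective plane is a curve of degree $d$. Josse and P\`ene \cite{JP} computed the class of
the caustic produced by one reflection in $\C$. Their answer depends on the branches of $\C$
and on their position with respect to the source, the cyclic points $I,J$ and the line at
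infinity $\ell_\infty$. We use the same local data to follow rays that are reflected a large
number of times, and we ask how far these rays determine the mirror.

Let $L$ be the perimeter of $\Gamma$, and let $L_q$ be the length of any closed billiard
trajectory that goes once around $\Gamma$ with $q$ reflections. Marvizi and Melrose
\cite{MM} proved that
\begin{equation}\label{Lq}
L_q\sim L-\sum_{j\ge1}\ell_jq^{-2j}\qquad(q\to\infty).
\end{equation}
The coefficients $\ell_j$ are equivalent to a sequence of curvature integrals, the
\emph{Marvizi--Melrose invariants}. These also describe the lengths of the caustics close
to $\Gamma$ (see \cite{Vig}), and they are determined by the Dirichlet spectrum of the
domain bounded by $\Gamma$ \cite{MM,Zhou}.

Kac \cite{Kac} asked whether the Dirichlet spectrum determines a plane domain. For smooth
domains, a weaker question going back to Sarnak \cite{Sarnak} is whether isospectral sets are
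finite, or at least contain no nontrivial continuous family. They are known to be compact
\cite{OPS}. The main rigidity theorems \cite{Z,DKW,HZ} concern symmetric or nearly circular
domains.

Our purpose is to prove finiteness among algebraic ovals of bounded degree,
\textbf{without any symmetry} and \textbf{without any closeness to an ellipse}. The curve $\C$
may have any genus, any flexes and any position with respect to $I$, $J$ and $\ell_\infty$.
It may be singular, provided that it avoids two kinds of singular branches.

In Section \ref{sec1} we describe the complex billiard map near each branch of $\C$. In
Section \ref{sec2} we express the Marvizi--Melrose invariants as periods on a flat surface,
in which the oval is the core of a cylinder.

In Section \ref{sec3} we state the finiteness theorem and deduce its spectral consequences.
Section \ref{sec4} gives examples, and Section \ref{sec5} compares the result and the method
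with earlier work.

In Section \ref{proof} we prove the theorem. We first show that the periods bound the width
of the cylinder from below, even for curves that are not real. We then deduce that complex
isospectral families are algebraic and trivial.

In Appendix \ref{app} we prove that the three recurrences which model the billiard near the
cone points of the flat surface are not integrable.

\section{Branches of the mirror and billiard map}\label{sec1}
Let $\C$ be an irreducible complex plane curve of degree $d\ge2$. We write $x_1,x_2$ for the
affine coordinates and we set $z=x_1+ix_2$, $w=x_1-ix_2$. A \emph{complex motion} is a map
$(z,w)\mapsto(\lambda z+z_0,\lambda^{-1}w+w_0)$. We put
$$u^2=\frac{dz}{dw},\qquad ds=u\,dw,\qquad d\psi=\frac{du}{iu},\qquad
\kappa=\frac{d\psi}{ds},\qquad \eta=\kappa^{2/3}ds .$$
On an oval, $u=e^{i\psi}$ is the unit tangent vector, $\kappa$ is the curvature and $\eta$ is
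the differential of the Lazutkin parameter \cite{Laz}. Let $X$ be the compact Riemann surface
of the field $\mathbb C(z,w,u,\kappa^{1/3})$. It is the cyclic cover of the normalization of
$\C$ given by a sixth root of $\kappa^2$, and its deck group acts faithfully on $\eta$ by
roots of unity.

For a branch $\B$ of $\C$, let $e$ be its multiplicity and let $\iota>e$ be its intersection
number with its tangent line.

\begin{defi}\label{adm}
Let $\B$ be a branch whose centre is neither $I$ nor $J$. We call $\B$ \textbf{ordinary} if
$e=1$, $\iota=2$ and its tangent is not $\ell_\infty$. We call $\B$ \textbf{exceptional} if
$e\ge2$ and
$$\iota=2e,\qquad\text{or}\qquad \iota<2e\ \text{ and the tangent of $\B$ is }\ell_\infty .$$
The curve $\C$ is \textbf{admissible} if it has no exceptional branch. An algebraic oval is
admissible if its Zariski closure is.
\end{defi}

Let $t$ be a primitive parameter of a branch, and let $\asymp$ denote equality up to a unit.
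There are nonzero integers $a<b$ such that one of the following holds.
\begin{itemize}
\item \emph{First kind:} $u$ has a finite nonzero limit. After a complex motion,
$x_1\asymp t^a$ and $x_2\asymp t^b$. We put $\rho=(2b-a)/3$.
\item \emph{Second kind:} $u$ tends to $0$ or $\infty$. After a translation, and after
exchanging $z$ and $w$ if necessary, $w\asymp t^a$ and $z\asymp t^b$. We put $\rho=(a+b)/6$.
\end{itemize}
Since $\eta^3=ds\,d\psi^2$, we have $\eta\asymp t^{\rho-1}dt$ in both cases.

Let $X^\circ\subset X$ be the set of points over ordinary branches; its complement is finite.
An ordinary branch is of the first kind with $(a,b)=(1,2)$ or $(-1,1)$, or of the second kind
with $(a,b)=(1,2)$. In the last case we speak of an \emph{isotropic point}. The isotropic
points are exactly the ramification points of the cover that lie in $X^\circ$. They are simple
zeros or poles of $u$, and $u$ has no other zero or pole in $X^\circ$. The form $\eta$ has
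neither zero nor pole in $X^\circ$, so $|\eta|$ is a flat metric. A point of
$X\setminus X^\circ$ is at finite distance for this metric if and only if $\rho>0$. We then
call it a \emph{conical point}.

\begin{lem}\label{phase}
There is a germ $\M$ of complex surface along $X^\circ$ on which the billiard map $f$,
sending a short chord to the reflected chord, is holomorphic and preserves a holomorphic
$2$-form $\Omega$. Near each point of $X^\circ$ there are coordinates $(\xi,y)$ with
$X^\circ=\{y=0\}$ and
$$f(\xi,y)=(\xi+y,\,y+O(y^2)),\qquad \Omega=yU\,d\xi\wedge dy,\qquad U(\xi,0)\,d\xi^3=\eta^3 .$$
Away from the isotropic points, the values $\theta_0,\theta_1,\theta_2$ of a primitive of
$\eta$ at three successive points of reflection satisfy
\begin{equation}\label{laz}
\theta_2-2\theta_1+\theta_0=O((\theta_1-\theta_0)^4).
\end{equation}
\end{lem}
\begin{proof}
An oriented line with direction $u=e^{i\psi}$ has an equation $z/u-wu=2ip$. The reflection at
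a point $m$ changes the direction $u_0$ into $u_1$, where $u_0u_1=u(m)^2$, and it preserves
$dp\wedge d\psi$. We take for $\Omega$ a constant multiple of this form.

Near a non-isotropic point, a point of $\M$ is a chord $(t_0,t_1)$. Its angle $\psi(t_0,t_1)$
is holomorphic and symmetric, and the next chord is given by
$$\psi(t_0,t_1)+\psi(t_1,t_2)=2\psi(t_1,t_1).$$
At a finite point the partial derivatives of $\psi$ do not vanish. At a point at infinity
$\psi\asymp t_0t_1$, and we divide the equation by $t_1$. In both cases the implicit function
theorem gives $t_2-2t_1+t_0=O((t_1-t_0)^2)$. Moreover $(p,\psi)$ are coordinates on the space
of unordered pairs $\{t_0,t_1\}$, so $\Omega\asymp(t_1-t_0)\,dt_0\wedge dt_1$. We take
$(\xi,y)=(t_0,t_1-t_0)$.

Near an isotropic point, say $u=0$, the coordinates $z,w$ are holomorphic functions of $v=u^2$,
with $z(0)=0$, $z'(v)=vw'(v)$ and $w'(0)\ne0$. We describe a chord by its direction $u_1$ and by
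the direction $u_0$ of the preceding chord. At the neighbouring points of $X^\circ$ this is
only a change of coordinates, and we use it to extend $\M$. We have $2ip=u_1E(u_0,u_1)$, where
$$E=u_1^{-2}z(u_0u_1)-w(u_0u_1),\qquad \partial E/\partial u_0=(u_0-u_1)\,w'(u_0u_1).$$
The function $E$ is holomorphic, and the next direction $u_2$ is the second root of
$E(u_2,u_1)=E(u_0,u_1)$. Hence $u_2-2u_1+u_0=O((u_1-u_0)^2)$ and
$\Omega\asymp(u_1-u_0)\,du_0\wedge du_1$. We take $(\xi,y)=(u_0,u_1-u_0)$.

In arclength, the density of $dp\wedge d\psi$ is, up to sign, the mixed derivative of the chord
length, which is $\kappa^2(s_1-s_0)/4+O((s_1-s_0)^2)$. So we can normalize $\Omega$ as stated.
Finally take $\xi=\theta_0$. Then $U=1+O(y^2)$, because $U$ is symmetric in the two endpoints.
By reversibility, the left side of \eqref{laz} is an even function of
$v=(\theta_2-\theta_0)/2$, say $g(\theta_1)v^2+O(v^4)$. This gives
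$f^*\Omega=(1+3gy+O(y^2))\Omega$, so $g=0$.
\end{proof}

For $c>0$ we set
$$S_c(s)=\frac{e^{cs}-1}{c\,(e^s-1)}.$$

\begin{lem}\label{cone}
Consider a conical point of an admissible curve. Choose $t$ so that the primitive of $\eta$
vanishing at this point is $\theta=t^\rho$, and put $y=\theta_1-\theta_0$. Then
\begin{equation}\label{inner}
\theta_2-2\theta_1+\theta_0=\frac{y^4}{\theta_1^3}\,G\Big(t_1,\frac y{\theta_1}\Big),\qquad
\Omega=y\,U\Big(t_1,\frac y{\theta_1}\Big)\,d\theta_1\wedge dy,
\end{equation}
where $G$ and $U$ are holomorphic near $(0,0)$ and $U(t,0)=1$. Call \textbf{model} the
recurrence obtained by replacing $G$ with $G(0,\cdot)$. In the variables
$s=\mu\log(\theta_1/\theta_0)$ and $s'=\mu\log(\theta_2/\theta_1)$, where $\mu=|a|/\rho$, it is
one of
\begin{align}
S_c(s')+S_c(-s)&=2, && c>1,\ c\ne2,\tag{A}\\
S_c(s')\,S_c(-s)&=1, && c>1,\ c\ne2,\tag{B}\\
e^{s'-s}S_c(s')\,S_c(-s)&=1, && c>1.\tag{C}
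\end{align}
Only finitely many models occur in a given degree.
\end{lem}
\begin{proof}
Slopes are taken in the coordinates $(x_1,x_2)$ for the first kind and $(w,z)$ for the second.
The slope of the chord $(t_1,t_2)$, divided by the slope of the tangent at $t_1$, is holomorphic
in $(t_1,s')$. For $t_1=0$ it equals $S_{b/a}(s')$ if $0<a<b$, and $e^{s'}S_{b/|a|}(s')$ if
$a<0<b$. These functions have nonzero derivative at $s'=0$.

For the second kind, the reflection law says that the ratios of the two chords through $t_1$
have product $1$. Since $a+b>0$, we get (B) with $c=b/a=\iota/e$, or (C) with $c=b/|a|$.

For the first kind the slopes tend to $0$, and the law says that the two ratios have sum
$2+O(t_1)$. If $0<a<b$, we get (A) with $c=b/a=\iota/e$. If $a<0<b$, the identity
$k(e^sS_k(s)-1)=(k+1)(S_{k+1}(s)-1)$ gives (A) with $c=1+b/|a|=\iota/e$. If $a<b<0$, the tangent
is $\ell_\infty$, $e=b-a$ and $\iota=|a|$. Then $\rho>0$ means $\iota<2e$, so the branch is
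exceptional. Likewise $c=2$ in (A) or (B) would make the branch ordinary or exceptional.

By the implicit function theorem, $s'$ is holomorphic in $(t_1,s)$. Together with \eqref{laz},
this gives the first formula. The form $dp\wedge d\psi$ is the product of
$t_1^{3\rho}\,d\log t_1\wedge ds$ and a holomorphic function of $(t_1,s)$, which gives the second.
The last assertion follows from $|a|,|b|\le d$.
\end{proof}

\section{Periods and cylinders}\label{sec2}
The operator $f^*-1$ raises the order of vanishing along $X^\circ$. So $\log f^*$ is a formal
vector field on $\M$, and it preserves $\Omega$. It has a unique formal Hamiltonian $H$ vanishing
on $X^\circ$, and $H=Uy^3/3+O(y^4)$. We write $H=h^3/3$, the cube root being fixed by $\eta$.

A local retraction of $\M$ onto $X^\circ$ and the function $h$ give formal product coordinates,
in which
$$\Omega=\Big(\sum_{k\ge0}h^k\eta_k\Big)\wedge h\,dh,\qquad \eta_0=\eta .$$
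Changing the retraction adds exact forms to the $1$-forms $\eta_k$. We use the retraction that
sends a chord to its first endpoint. Then $\eta_k$ is obtained from $z,w,u,\kappa^{1/3}$ by
universal rational operations and differentiations, so it is meromorphic on $X$. Its only
possible poles in $X^\circ$ are the isotropic points. It has no residue there, because
Lemma \ref{phase} provides another retraction which is holomorphic at such a point.

\begin{defi}
The \textbf{periods} of a closed curve $\gamma$ in $X^\circ$ are the numbers
$\I_k(\gamma)=\oint_\gamma\eta_k$, $k\ge0$.
\end{defi}

They depend only on the homotopy class of $\gamma$ in $X^\circ$. Reversing the chords preserves
$\Omega$ and conjugates $f$ to $f^{-1}$, so it changes $h$ into $-h$. Hence $\I_k=0$ for odd $k$.

A positively oriented algebraic oval, with the positive value of $\kappa^{1/3}$, lifts to a simple
closed curve in $X^\circ$. In this case $h^2$ is a constant multiple of the interpolating
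Hamiltonian of \cite{MM}, and the $\I_{2k}$ are the Marvizi--Melrose invariants, up to universal
nonzero factors. They determine the coefficients $\ell_j$ of \eqref{Lq} and are determined by them
\cite[Theorem 5.15]{MM}.

\begin{defi}
A \textbf{cylinder} is a holomorphic embedding in $X^\circ$ of an annulus
$\{r_-<\Im\theta<r_+\}\subset\mathbb C/\mathbb Z$, under which $\eta=d\theta$. Its \textbf{width}
is $r_+-r_-$. Its periods are those of a \textbf{core} $\{\Im\theta=\mathrm{const}\}$.
\end{defi}

After a homothety we may assume that an oval has $\I_0=1$; it is then a core of a cylinder.

Suppose that $d\ge3$. By Pl\"ucker's formulas $\C$ has a flex or a singular branch, so $X^\circ$
is not a torus. Every cylinder therefore extends to a maximal one. A boundary circle of a maximal
cylinder that lies at finite height passes at least once through a conical point. The number of
such passages is at most some $\nu=\nu(d)$, because the number of conical points and their cone
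angles are bounded in terms of $d$.

\section{Finiteness of isospectral sets}\label{sec3}
\begin{thm}\label{main}
Let $d\ge2$. Up to isometry, only finitely many admissible algebraic ovals of degree at most $d$
have a given perimeter and given Marvizi--Melrose invariants.
\end{thm}

The \emph{length spectrum} of an oval is the set of lengths of its closed billiard trajectories.
The \emph{marked length spectrum} assigns to each rational rotation number the largest of the
corresponding lengths.

\begin{coro}\label{spec}
Let ``spectrum'' mean Dirichlet spectrum, length spectrum or marked length spectrum.
\begin{enumerate}
\item Up to isometry, only finitely many admissible algebraic ovals of degree at most $d$ have a
given spectrum.
\item In a continuous one-parameter family of admissible algebraic ovals with constant spectrum,
all the ovals are isometric. No bound on the degrees is required.
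\end{enumerate}
\end{coro}
\begin{proof}
The marked length spectrum determines the expansion \eqref{Lq}. For an algebraic oval, the closed
trajectories with a given number of reflections have finitely many lengths, since these are critical
values of a semialgebraic function. A closed trajectory of length at most $L$ with many reflections
has a very short chord. By \eqref{laz} all its chords are short, so it goes once around the oval.
Thus $L$ is the smallest accumulation point of the length spectrum, and the lengths just below $L$
are those in \eqref{Lq}.

This is the noncoincidence condition under which the Dirichlet spectrum determines \eqref{Lq}
\cite[Theorem 7.4]{MM}; see also \cite[Proposition 2]{Zhou}. It also shows that the length spectrum
determines \eqref{Lq} up to a shift of $q$. The shift is zero, because $\ell_1\neq0$ and there is no
term in $q^{-3}$. So (1) follows from Theorem \ref{main}.

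By (1), the family in (2) meets countably many isometry classes. These classes form a connected set
for the Hausdorff distance modulo isometries, so there is only one.
\end{proof}

\section{Examples}\label{sec4}
\subsection{Nonsingular, nodal and cuspidal curves}
A curve whose branches are all smooth is admissible. This covers all nonsingular curves and all nodal
curves. Ordinary cusps ($e=2$, $\iota=3$) are allowed too, if their tangent is not $\ell_\infty$. For a
generic curve the conical points lie over the flexes, and the model is (A) with $c=3$. For the Cassini
ovals $(z^2-1)(w^2-1)=R$, $R>4$, the branches at the cyclic points have $(a,b)=(-1,2)$ and give the
model (C) with $c=2$.

\subsection{Trigonometric support functions}
Suppose that the support function of $\Gamma$ is a trigonometric polynomial of degree $n$. Then $z$ and
$w$ are Laurent polynomials in $u$, and $d\le2n+2$. The branches $u=0$ and $u=\infty$ are centred at the
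cyclic points. On every other branch $\psi$ is a primitive parameter, so $\iota=e+1$ and the branch is not
exceptional. Hence these ovals are admissible, and Corollary \ref{spec} applies to them. They are
$C^\infty$-dense among all ovals.

\section{On earlier rigidity results}\label{sec5}
Zelditch \cite{Z} proved spectral determination in a generic class of analytic domains with an axis of
symmetry. De Simoi, Kaloshin and Wei \cite{DKW} proved the rigidity of the length spectrum for axially
symmetric domains close to a circle. Hezari and Zelditch \cite{HZ} proved that ellipses of small
eccentricity are spectrally determined. These results allow competitors that are not algebraic, but they
do not apply to a general asymmetric oval far from the circle.

The set of smooth ovals with given perimeter and Marvizi--Melrose invariants is compact modulo isometries
\cite{Vig}. It need not be a point \cite{BK}, and it can contain continuous families \cite{Vig}. So
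Theorem \ref{main} is false for smooth ovals. Zhou \cite{Zhou} recently proved that the growth of these
invariants detects the analyticity of a real oval. Proposition \ref{width} below is close to this in
spirit. However, we need it for complex curves, where the positivity used in \cite{Zhou} is not available.

The plan of the proof follows McMullen's finiteness theorem for the multipliers of rational maps
\cite{McM}, extended to H\'enon maps in \cite{CD}: one shows that isospectral families are stable, and that
stable algebraic families are trivial. Here stability is the persistence of a cylinder, and the second step
is a form of Shiga's theorem on the irreducibility of monodromy \cite{Shiga}.

Several tools also come from elsewhere. Invariant curves with complex rotation numbers are studied in
\cite{CMS,FKT}. An exponential upper bound like that of Proposition \ref{watson} is proved for real ovals in
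\cite{MRT1}, and the role of the zeros and singularities of the curvature in the Lazutkin parameter is
discussed in \cite{MRT2}. The reduction to a homogeneous model is Lazutkin's method for the splitting of
separatrices \cite{GL}. The description of a trajectory by the directions of its chords appears in
\cite{BM}, and complex reflection near arbitrary branches is analysed in \cite{Glu}.

We do not prove uniqueness, and we obtain no bound on the number of isospectral ovals. We also leave open the
case of exceptional branches. Admissibility enters only through Lemma \ref{cone}.

\section{Proof of Theorem \ref{main}}\label{proof}
The main step is the following statement.

\begin{prop}\label{width}
Let $Z'$ be a cylinder of some curve, and let $d\ge3$. There is $W_0>0$ such that every maximal cylinder of an
admissible curve of degree $d$ with the same periods as $Z'$ has width at least $W_0$.
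\end{prop}

To prove it we measure how far the loops with $q$ reflections are from being periodic. This defect is
exponentially small in $q$, and we show that it is comparatively large in a thin cylinder. We then show that the
periods detect its size.

\subsection{Normal coordinates and defect}
Let $Z$ be a cylinder and put $\omega=h/\sum_k\I_kh^k=h+O(h^3)$. On the level curves of $h$, the form
$\omega h^{-1}\sum h^k\eta_k$ has period $1$. A primitive $\hat\theta$ of it is a formal function with values in
$\mathbb C/\mathbb Z$, and
\begin{equation}\label{formal}
f(\hat\theta,\omega)=(\hat\theta+\omega,\omega),\qquad \Omega=d\hat\theta\wedge dA(\omega),\qquad
dA=\frac{h^2dh}{\omega}.
\end{equation}
The series $A(\omega)=\omega^2/2+\cdots$ depends only on the periods.

An open Riemann surface is Stein, and so it has a Stein neighbourhood in any complex manifold in which it is
embedded \cite{Siu}. By Cartan's Theorem B there is a holomorphic function $\theta=\hat\theta+O(h^{20})$ near $Z$
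in $\M$, equal on $Z$ to the coordinate of the cylinder. With $y=\theta\circ f-\theta$ we get \emph{normal
coordinates}, in which
$$f(\theta,y)=(\theta+y,\,y+O(y^{20}))$$
uniformly over compact sets. If $Z$ is maximal and of finite width, we perform this construction on a slightly
larger immersed annulus, obtained by adding thin neighbourhoods of the open boundary segments between conical
points. The estimate then holds up to the boundary, away from the conical points.

Away from the isotropic points we have $y=\theta_1-\theta_0+O(y^3)$, because $\omega$ is odd under reversal of the
chord $(\theta_0,\theta_1)$. Writing $\theta=\theta_0+\alpha(\theta_0)y+O(y^2)$ and computing $\theta\circ f-\theta$,
we find $\alpha'=0$. Thus
\begin{equation}\label{chart}
\theta=\theta_0+\alpha y+O(y^2),\qquad y=\theta_1-\theta_0+O(y^3),\qquad \alpha\text{ constant}.
\end{equation}

Let $q$ be large. Let $F$ be the lift of $f^q$ followed by $\theta\mapsto\theta-1$, and put
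$p=\theta\circ F-\theta=qy-1+O(q^{-15})$. Over a compact subannulus of $Z$, and for $|p|$ less than a small
constant, $(\theta,p)$ are coordinates and
\begin{equation}\label{F}
\begin{gathered}
F(\theta,p)=(\theta+p,\,p+b(\theta,p)),\qquad b=O(q^{-15}),\\
f(\theta,p)=\Big(\theta+\frac{1+p}q,\,p\Big)+O(q^{-15}),\\
q^2\Omega=\varrho\,d\theta\wedge dp,\qquad \varrho=1+p+o(1),\qquad \partial_\theta\varrho=O(q^{-15}).
\end{gathered}
\end{equation}
The \emph{defect} $D_q(\theta)$ is the value of $q(y\circ F-y)$ at the point over $\theta$ where
$\theta\circ F=\theta$. On compact subannuli, $b_0(\theta):=b(\theta,0)=(1+o(1))D_q(\theta)$.

The \emph{action} of a closed curve in $\M$ is the integral of $\Omega$ over an annulus joining it to a curve in
$X^\circ$. It is preserved by $f$, since $f$ preserves $\Omega$ and fixes $X^\circ$ pointwise.

\subsection{Invariant circles with complex rotation number}
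Let $T(\theta,p)=(\theta+p,p+b(\theta,p))$ be either $F$, or $f$ with $p=y$. Fix a height $r_0$ in the cylinder.
For $0<r\le1$ and $v=\sum v^{(j)}e^{2\pi ij(\varphi-ir_0)}$, put $\|v\|_r=\sum|v^{(j)}|e^{2\pi|j|r}$. This is a Banach
algebra norm.

\begin{lem}\label{circle}
There is an absolute constant $c_0>0$ with the following property. Let $\eps\ne0$ be small, with
$\Im\eps\ge|\eps|^2$. Suppose that $|b|\le\chi|\eps|^2$ for $|\Im\theta-r_0|<3r$ and $|p-\eps|<|\eps|/2$, where
$\chi\le c_0r^2$. Then there is a unique pair $(v_1,v_2)$ of functions of mean zero, with $\|v_1\|_r\le r/4$ and
$\|v_2\|_r\le1/8$, such that
$$\gamma(\varphi)=(\varphi+v_1(\varphi),\,\eps+\eps v_2(\varphi))\qquad\text{satisfies}\qquad
T(\gamma(\varphi))=\gamma(\varphi+\eps).$$
It has norm $O(\chi/r)$ and depends holomorphically on $\eps$.
\end{lem}
\begin{proof}
For $j\ne0$, the number $|e^{2\pi ij\eps}-1|/|\eps|$ is bounded below by an absolute constant. This is clear if
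$|j\eps|\le1/2$, and otherwise $|j|\Im\eps\ge|\eps|/2$. So the operator $\nabla v=(v(\cdot+\eps)-v)/\eps$ has a bounded
inverse on functions of mean zero. Consider the equations
\begin{equation}\label{fix}
v_1=\eps^{-2}\nabla^{-2}(b\circ\gamma-\lambda),\qquad v_2=\eps^{-2}\nabla^{-1}(b\circ\gamma-\lambda),
\end{equation}
where $\lambda$ is the mean of $b\circ\gamma$. By Taylor's formula and Cauchy's estimates, the map
$(v_1,v_2)\mapsto\eps^{-2}b\circ\gamma$ is holomorphic and $O(\chi/r)$ on twice the given ball. Its Lipschitz constant on
the ball is therefore $O(\chi/r^2)$, and \eqref{fix} has a unique solution by contraction.

The solution extends to the convex hull of the strip and of its translate by $\eps$, and it stays small there. It
satisfies $T(\gamma(\varphi))=\gamma(\varphi+\eps)+(0,\lambda)$. The loops $\gamma$ and $\gamma(\cdot+\eps)$ bound a
holomorphic annulus, so they have the same action. So do $\gamma$ and $T\circ\gamma$. Hence $\Omega$ has integral zero
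over the annulus $\gamma(\varphi+\eps)+(0,t\lambda)$, $0\le t\le1$. The density of $\Omega$ is nearly constant on this
annulus, so $\lambda=0$.
\end{proof}

For $T=f$ and a fixed small $r$, the lemma applies to every $\eps=\omega$ in a small disc
$\mathcal H=\{\Im(-1/\omega)>C\}$. Let $\A(\omega)$ be the action of the resulting circle.

\begin{prop}\label{watson}
\begin{enumerate}
\item If two cylinders have the same periods, their functions $\A$ coincide on some disc $\mathcal H$.
\item On a neighbourhood of any core we have $|D_q|\le e^{-c_1q}$ for some $c_1>0$ and all large $q$.
\end{enumerate}
\end{prop}
\begin{proof}
For large $n$, keep in \eqref{fix} only the frequencies $0<|j|\le n$. No small divisor occurs for $|\omega|\le1/(2n)$, so
the truncated system has a solution $\gamma_n$ for all these $\omega$. It is bounded and holomorphic in $\omega$, including
at $0$. Let $\A_n$ be its action. The map in \eqref{fix} also contracts the norm $\|\cdot\|_{r/2}$, in which the omitted
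frequencies are $O(e^{-\pi rn})$. Hence $\A_n-\A_{n+1}$ and $\A_n-\A$ are $O(e^{-\pi rn})$ wherever they are defined, and the
same holds for the solutions themselves.

As $n\to\infty$, the Taylor series of $\gamma_n$ at $\omega=0$ converges, coefficient by coefficient, to the unique formal
solution of \eqref{fix}. By \eqref{formal} this solution parametrizes a level curve of $h$, and its action is $A(\omega)$, up
to a sign fixed by the orientation.

(1) Let $\delta_n=\sum_j\delta_{n,j}\omega^j$ be the difference of the functions $\A_n$ of the two cylinders. Then
$\delta_{n,j}\to0$ as $n\to\infty$. For $j\le\pi rn/4$, Cauchy's estimates give
$$|\delta_{n,j}|\le C\sum_{k\ge n}e^{-\pi rk}(2k+2)^j\le C'e^{-\pi rn}(2n+2)^j .$$
For all $j$ we have $|\delta_{n,j}|\le C(2n)^j$. So $\delta_n$ is exponentially small in $n$ for $|\omega|\le1/(4n+4)$. It
follows that the difference of the two functions $\A$ is $O(e^{-c_2/|\omega|})$ on $\mathcal H$, with $c_2>0$. In the variable
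$-1/\omega$ it is holomorphic in a half-plane and decays exponentially in the modulus. By the Phragm\'en--Lindel\"of
principle it vanishes.

(2) Take $\omega=1/q$ and $n=\lfloor q/2\rfloor$. On the strip $|\Im\varphi-r_0|<r/2$ we have
$f(\gamma_n(\varphi))=\gamma_n(\varphi+\omega)+(0,\lambda+O(e^{-\pi rn}))$. The argument that ends the proof of
Lemma \ref{circle} gives $\lambda=O(e^{-\pi rn})$. The first $q$ iterates of $f$ have derivatives $O(q)$, so $F$ moves the
points of $\gamma_n$ by an exponentially small amount. Thus $p$ and $b$ are exponentially small along $\gamma_n$, and so
is $b_0$.
\end{proof}

\subsection{A lower bound for the defect}
We first follow a trajectory past one conical point of an admissible curve, placed at $\theta=0$. Fix a small $\delta>0$ and
put $n_*=\lfloor\delta q\rfloor$. Let $|q\omega-1|\le1/10$, let $|\Re\tau|\le5$, and let $Y=-\Im\tau$ lie between a large
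constant and $\delta q$. Consider the trajectory with vertices $\theta_n=\omega x_n$ that starts with
$$x_{-n_*}=\tau-n_*,\qquad x_{-n_*+1}=\tau-n_*+1 .$$
Define $k=k(\tau,\omega)$ and $\tau'$ by
$$x_{n_*+1}-x_{n_*}=1+k,\qquad x_{n_*}=(1+k)(\tau'+n_*).$$

\begin{lem}\label{pass}
The trajectory is defined up to the index $n_*+1$. We have $k=O(Y^{-2})$, $\tau'-\tau=O(Y^{-1})$ and
$$k(\tau,\omega)=\sum_{n\ge1}k_n(\omega)e^{-2\pi in\tau}+O(q^{-2}),$$
where the $k_n$ are holomorphic and $|k_n|\le C^n$. There is $n_0=n_0(d)$ such that $k_n(1/q)$ has a nonzero limit as
$q\to\infty$ for some $n\le n_0$.
\end{lem}
\begin{proof}
We work on slightly larger ranges of $\tau$ and $\omega$, so that Cauchy's estimates apply. As long as $|x_n-x_{n-1}|\le2$ and
$|x_n|\ge|\tau+n|/2$, formula \eqref{inner} gives
$$|x_{n+1}-2x_n+x_{n-1}|\le C|\tau+n|^{-3}.$$
Summing, we get $x_{n+1}-x_n-1=O(|\tau+n|^{-2})$ and $x_n-\tau-n=O(|\tau+n|^{-1})$ for $n\le0$. For $n\ge0$ the bounds are
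$O(Y^{-2})$ and $O(Y^{-1}+nY^{-2})$. So both conditions persist by induction. The estimates of $k$ and $\tau'-\tau$ follow from
$\sum|\tau+n|^{-3}=O(Y^{-2})$ and $\sum|n||\tau+n|^{-3}=O(Y^{-1})$.

The second differences at the two ends are $O(q^{-3})$. So the shifted trajectory $(\theta_{n+1})$ has parameters
$\tau+1+O(q^{-2})$ and $\omega(1+O(q^{-3}))$, and its value of $k$ differs by $O(q^{-3})$. Therefore
$$k(\tau+1,\omega)-k(\tau,\omega)=O(q^{-2}Y^{-2}+q^{-3}).$$
Apply Cauchy's formula with the periodic kernel $1/(e^{2\pi i(\tau-\sigma)}-1)$, on a rectangle $|\Re(\sigma-\tau)|\le1/2$ that
runs from a fixed depth to a depth of order $q$. The bottom side contributes $O(q^{-2})$, and so do the two vertical sides
together. The top side may be moved to a fixed horizontal position at the same cost. Expanding the kernel on it gives the stated
series.

Now let $q\to\infty$ with $\tau$ fixed and $\omega=1/q$. By dominated convergence, $(x_n)$ tends to the solution of the model
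described in Appendix \ref{app}, and $k$ tends to the function $k^\infty$ defined there. By Proposition \ref{model}, $k^\infty$
has a nonzero Fourier coefficient. Only finitely many models occur in degree $d$, which gives $n_0$.
\end{proof}

The contributions of several conical points can cancel to first order. The next lemma shows that they cannot cancel completely.

\begin{lem}\label{ax}
Let $0<\vartheta_1<\dots<\vartheta_l<1$ with $l\le\nu$. Let $Q_1,\dots,Q_l$ be polynomials of degree at most $n_0$, vanishing at
$0$ and not all zero. For small $\zeta=e^{-2\pi i\sigma(0)}$, let $\sigma:[0,1]\to\mathbb C$ be the continuous, piecewise affine
and nearly constant path with $\sigma(1)=\sigma(0)$ whose slope jumps by $Q_j(e^{-2\pi i\sigma(\vartheta_j)})$ at $\vartheta_j$ and
nowhere else. Then $\Delta(\zeta)=\sigma'(1)-\sigma'(0)$ vanishes at $\zeta=0$ to a finite order, at most some
$m_0=m_0(\nu,n_0)$.
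\end{lem}
\begin{proof}
The differences $v_j=\sigma(\vartheta_j)-\sigma(0)$ solve
$$v_j=-\sum_k\min(\vartheta_j,\vartheta_k)\,(1-\max(\vartheta_j,\vartheta_k))\,Q_k(\zeta e^{-2\pi iv_k}).$$
So the path exists and is unique. The Taylor coefficients of $\Delta$ are polynomials in the $\vartheta_j$ and in the coefficients
of the $Q_j$. By Hilbert's basis theorem, it is enough to prove that $\Delta\not\equiv0$.

Suppose that $\Delta\equiv0$, and discard the indices with $Q_j=0$. Regard $\sigma_j=\sigma(\vartheta_j)$ and
$\zeta_j=e^{-2\pi i\sigma_j}$ as functions of $\sigma(0)$. The closed path has no corner at its base point, so each $Q_j(\zeta_j)$
is a linear combination of the $\sigma_k$. Hence the $\zeta_j$ are algebraic over the field generated by the $\sigma_k$. If $r\ge1$
is the rank over $\mathbb Q$ of the $\sigma_k$ modulo constants, the field $\mathbb C(\sigma_j,\zeta_j)_j$ has transcendence degree
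at most $r$. But by Ax's theorem \cite{Ax}, $r$ holomorphic functions that are linearly independent over $\mathbb Q$ modulo
constants generate, with their exponentials, a field of transcendence degree at least $r+1$ over $\mathbb C$.
\end{proof}

\begin{prop}\label{lower}
There is $C_1=C_1(d)$ with the following property. Let $Z$ be a maximal cylinder of width $W\le1$ of an admissible curve of degree
$d$. Then there is a sequence of integers $q\to\infty$ along which
$$\max|D_q|\ge e^{-C_1qr}$$
on the core at distance $r$ from either boundary circle. This holds for large $q$, uniformly for $r$ in compact subsets of $(0,W)$.
\end{prop}
\begin{proof}
We treat the upper circle $\Im\theta=0$, starting from an arbitrary sequence of integers. The lower circle is then treated in the
same way along a further subsequence. Put $\delta_0=1/(8\nu)$. We translate $\theta$ so that the conical points
$\vartheta_1<\dots<\vartheta_l$ of the upper circle lie in $[4\delta_0,1-4\delta_0]$, and we take $\delta$ much smaller than
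$\delta_0$ and than their mutual distances.

Let $k_{j,n}$ be the coefficients $k_n(1/q)$ of Lemma \ref{pass} at $\vartheta_j$, and let $\alpha_j$ be the constant of
\eqref{chart} near this point. Put
$$Q_j^q(\zeta)=q\sum_{n\ge1}k_{j,n}\,e^{2\pi in(q\vartheta_j+\alpha_j)}\zeta^n,$$
and define $Y_q$ by
\begin{equation}\label{Yq}
q\sum_{j,n}|k_{j,n}|\,e^{-2\pi n(Y_q-2)}=\tfrac14 .
\end{equation}
By Lemma \ref{pass}, $n_0^{-1}\log q-C\le2\pi Y_q\le\log q+C$. Hence the terms of \eqref{Yq} with $n>n_0$ have sum
$O(q^{-1/n_0})$. Along a subsequence, the functions $Q_j^q(e^{-2\pi Y_q}\zeta)$ therefore converge to polynomials $Q_j$ as in
Lemma \ref{ax}.

Consider an orbit of $f$ that starts over a point of the rectangle
$$\mathcal R=\{|\Re\theta|\le\delta_0,\ \ Y_q/q\le-\Im\theta\le r\}.$$
At its $n$-th point put $\sigma_n=q\theta-n$ and $P_n=q^2y-q$, so that $\sigma_{n+1}=\sigma_n+P_n/q$. Assume $|P_0|\le1$. Away from
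the conical points, $P_n$ is constant up to $o(1)$, and $\sigma_n$ is up to $o(1)$ an affine function of $n/q$ with this slope. This
describes the whole orbit if its initial depth exceeds $\delta/2$.

Otherwise, choose an integer $n_j$ with $0\le\Re(\sigma_0+n_j-q\vartheta_j-\alpha_j)\le1$, and apply Lemma \ref{pass} between the
times $n_j-n_*$ and $n_j+n_*$. Let $\sigma$ be the value at time $n_j$ of the incoming affine function. By \eqref{chart}, the
parameters of the lemma satisfy
$$\omega=y+O(q^{-3}),\qquad q\omega\tau=\sigma+n_j-q\vartheta_j-\alpha_j+O(q^{-1}).$$
The same relations hold at the exit, with $\omega(1+k)$ and $\tau'$. Moreover $q\omega=1+O(1/q)$, so
$k_n(\omega)=k_{j,n}+O(C^n/q)$. Consequently, provided that $-\Im\sigma\ge Y_q-3/2$, the outgoing affine function has the value
$\sigma+o(1)$ at time $n_j$, and the slope has changed by $Q_j^q(e^{-2\pi i\sigma})+o(1)$. (The error $O(Y/q)$ in $\tau$ is
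harmless: for $Y\ge\sqrt q$ both the true change and $Q_j^q$ are $o(1)$.)

By \eqref{Yq}, the changes of slope have total size at most $1/4+o(1)$. So $|\sigma-\sigma_0|<3/2$ at each passage, and the proviso
holds by induction. Thus $|\sigma_q-\sigma_0-P_0|\le1/4+o(1)$. By Rouch\'e's theorem, exactly one $P_0$ gives $\sigma_q=\sigma_0$.
For this value $qD_q=P_q-P_0$. We conclude that $qD_q$ is holomorphic and bounded by $1$ on $\mathcal R$, and that for each fixed
large $Y_1$
$$qD_q\big(-i(Y_q+Y_1)/q\big)\longrightarrow\Delta(e^{-2\pi Y_1}).$$
By Lemma \ref{ax}, we can fix $Y_1$ so that this limit has modulus greater than $e^{-2\pi(m_0+1)Y_1}$.

Suppose that $\log|qD_q|\le-M$ on the bottom side of $\mathcal R$. The maximum principle gives, on $\mathcal R$,
$$\log|qD_q(\theta)|\le-M\cos\Big(\frac{\pi\Re\theta}{2\delta_0}\Big)\,
\frac{\sinh\big(\pi(-\Im\theta-Y_q/q)/2\delta_0\big)}{\sinh(\pi r/2\delta_0)} .$$
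At $\theta=-i(Y_q+Y_1)/q$ this yields $M\le4\delta_0(m_0+1)\,q\sinh(\pi r/2\delta_0)$. Since $r\le1$, and since $\delta_0$ and $m_0$
depend only on $d$, the proposition follows.
\end{proof}

\subsection{Proof of Proposition \ref{width}}
By Proposition \ref{watson}, the defect of $Z'$ is at most $e^{-c_1q}$ near some core. Put $W_0=\min(1,c_1/C_1)$, and suppose that a
maximal cylinder $Z$ with the same periods has width $W<W_0$. We let $q\to\infty$ along the sequence of Proposition \ref{lower},
passing to subsequences freely. We write $O^*(x)$ for $O(q^Cx)$ with some constant $C$.

\emph{The limit of the defect.} The logarithm of $\max_{\Im\theta=r}|b_0|$ is a convex function of $r$. By Proposition \ref{watson}
it is at most $-c_3q$ on the middle core, for some $c_3>0$. By Proposition \ref{lower} it is larger than this on two fixed cores close
to the two boundary circles. So it has a minimum at a height $r_q$ between these cores, and we may assume that $r_q$ converges. Write
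the minimal value as $\log(qN)$. Then $N$ is exponentially small, and
\begin{equation}\label{N}
qN\ge\tfrac12e^{-C_1Wq}.
\end{equation}
On compact intervals our convex function is $O(q)$, and hence so is its slope. The functions
$$R_q(\sigma)=\frac{b_0(ir_q+\sigma/q)}{qN}$$
therefore satisfy $|R_q|\le e^{C|\Im\sigma|}$ on strips whose width tends to infinity.

The maps $f$ and $F$ commute, and $F$ moves the point $(\theta,0)$ by $(0,b_0(\theta))$. By \eqref{F}, $F$ moves the point
$f(\theta,0)$ by $\big(O(b_0(\theta)/q),\,b_0(\theta)(1+O(q^{-15}))\big)$. It follows that $R_q(\sigma+1)-R_q(\sigma)=O(q^{-14})$ on
each fixed horizontal strip. Since $R_q$ has period $q$, it converges uniformly on such strips to an entire function $R$ of period $1$
and of exponential type. So $R$ is a trigonometric polynomial. The maximum of $|R|$ on a horizontal line is smallest on the real axis,
where it equals $1$.

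\emph{Circles close to the resonance.} We work where $|\Im\theta-r_q|\le4/q$, and we write
$b=b_0+b_1p+b_2p^2+O(p^3)$ and $\varrho_0=\varrho(\cdot,0)$. The invariance of $\Omega$ reads
$$\varrho(\theta+p,p+b)\,(1+\partial_pb-\partial_\theta b)=\varrho(\theta,p).$$
Its terms of order $0$ and $1$ in $p$ give
\begin{equation}\label{b12}
b_1=O(q^2N),\qquad 2\varrho_0b_2+\varrho_0'=O^*(N).
\end{equation}
In particular $b=O(qN+q^2N|p|+q^{-15}|p|^2)$. So Lemma \ref{circle} applies to $F$, with $r=1/q$ and $\chi=O(q^{-9})$, for all $\eps$
in the connected set
$$q^5\sqrt N\le|\eps|\le\eps_0,\qquad \Im\eps\ge|\eps|/2,$$
where $\eps_0$ is a small constant. By \eqref{N}, the defect of $Z'$ is smaller than $N$ by an exponential factor. So the lemma applies
to $Z'$ as well, for the same values of $\eps$.

If $|\eps|\ge\eps_0/2$, then $\omega=(1+\eps)/q$ lies in $\mathcal H$. The invariant circle of $f$ with rotation number $\omega$ is
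invariant under $F$, with rotation number $\eps$. By uniqueness it is the circle just constructed. By Proposition \ref{watson} and
analytic continuation, \emph{the circles of $Z$ and of $Z'$ have the same action for every $\eps$ in the above set.}

\emph{Computation of the action.} Take $\eps=itq^5\sqrt N$ with $1\le t\le2$. Along the circle of $Z$ we have
$p=\eps\,d\theta/d\varphi+O^*(\eps^2)$ and $b=\eps\,dp/d\varphi+O^*(\eps^3)$. With \eqref{b12} this gives
\begin{equation}\label{energy}
\frac d{d\theta}\Big(\frac{\varrho_0p^2}2\Big)=\varrho_0b_0+O^*(\eps^3).
\end{equation}
So the mean of $\varrho_0b_0$ is $O^*(N^{3/2})$, and $R$ has mean zero. By the minimum property of the real axis, \emph{$R$ has both
positive and negative frequencies.}

Put $m=\oint\sqrt{\varrho_0}\,d\theta=1+o(1)$, and let $\langle\cdot\rangle$ be the mean with respect to $\sqrt{\varrho_0}\,d\theta/m$.
Let $V$ be the primitive of $\varrho_0b_0-\oint\varrho_0b_0\,d\theta$ with $\langle V\rangle=0$. The approximate periodicity of $R_q$ and
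$\varrho_0$ shows that $V(ir_q+\sigma/q)/N$ converges, uniformly on horizontal strips, to the primitive $V_\infty$ of $R$ with mean zero.
By \eqref{energy},
$$\varrho_0p^2=E^2+2V+O^*(\eps^3)$$
along the circle, for a constant $E=\eps(1+o(1))$. Put $x=\sqrt N/E$ and
$$\Phi_\pm(x)=\big\langle(1+2x^2V/N)^{\pm1/2}\big\rangle .$$
The functions $\Phi_\pm$ are holomorphic and bounded on a fixed disc about $0$. The identity $\oint d\varphi=1$ gives
$E=\eps m\Phi_-(x)+O^*(\eps^2)$. Up to a sign and to a constant independent of $\eps$, the product of the action by $q^2$ is
$$\oint\varrho_0p\,d\theta+O(\eps^2)=mE\Phi_+(x)+O^*(\eps^2)=\eps m^2\Phi_+(x)\Phi_-(x)+O^*(\eps^2).$$
For $Z'$ the same computation gives $\eps m'^2(1+O(e^{-c_4q}))$, with $m'=1+o(1)$ and $c_4>0$.

We equate the two actions and divide by $\eps$. The difference of the two constants is $O(\eps)$, and
$1/\eps=(1+O^*(\eps))\,mx\Phi_-(x)/\sqrt N$. So there is a number $B_q=O(q^5)$ such that the function
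$$m^2\Phi_+(x)\Phi_-(x)-m'^2+B_q\,x\,\Phi_-(x)$$
is exponentially small in $q$ at the points $x=(1+o(1))/(itq^5)$, $1\le t\le2$. This function is $O(q^5)$ on a fixed disc. Lagrange
interpolation at $j+2$ of these points shows that its $j$-th Taylor coefficient tends to $0$, for every $j$. For $j=1$ we get $B_q\to0$.
In the limit, for small $x$,
$$\int_0^1(1+2x^2V_\infty)^{1/2}d\sigma\cdot\int_0^1(1+2x^2V_\infty)^{-1/2}d\sigma=1 .$$

We know that $\int_0^1V_\infty\,d\sigma=0$. For $j\ge2$ we have $\binom{1/2}j+\binom{-1/2}j=\frac{2j-2}{2j-1}\binom{-1/2}j\ne0$, so
$\int_0^1V_\infty^j\,d\sigma=0$ for all $j\ge1$, by induction. By a theorem of Duistermaat and van der Kallen \cite{DvK}, a Laurent
polynomial in $\zeta$ whose positive powers all have constant term zero is a polynomial in $\zeta$ or in $\zeta^{-1}$. But $V_\infty$ has
both positive and negative frequencies. This contradiction proves Proposition \ref{width}. \qed

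\subsection{Isospectral families}
We can now prove Theorem \ref{main}. For ellipses, $\I_0^3/L$ is invariant under homothety. It is a positive analytic function of the
eccentricity on $[0,1)$ and tends to $0$ at $1$, so it takes each value finitely often. This settles degree $2$.

We now fix a degree $d\ge3$, and we consider the admissible ovals of degree $d$ with the same periods $\I_k$ as a given one. We rescale
them so that $\I_0=1$. It is enough to show that their Zariski closures lie in finitely many orbits of the group of complex motions.
Indeed, the real points of such an orbit form a semialgebraic manifold on which the real motions act with open orbits. So they fall into
finitely many real orbits, and each real curve contains finitely many ovals.

We shall use the following remark.
\begin{equation}\label{rigid}
\text{\emph{The triple $(X,\eta,\operatorname{div}u)$ determines $\C$ up to a complex motion.}}
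\end{equation}
Indeed, it determines $u$ up to a constant factor, hence $d\psi$ and $ds=\eta^3/d\psi^2$, and we have $dz=u\,ds$ and $dw=u^{-1}ds$.

\emph{Peripheral ovals.} The lift of an oval is not null-homotopic in $X^\circ$, since $\I_0\ne0$. Suppose that it is peripheral, that
is, it bounds a once-punctured disc. Complex conjugation exchanges its two sides, so $(X^\circ,\eta)$ is
$(\mathbb C/\mathbb Z,d\theta)$. After a translation, the deck group is contained in $\{\theta\mapsto\pm\theta\}$. Then the zeros and
poles of $u$ lie among four fixed points of $X$, and the degree of $u$ is bounded in terms of $d$. By \eqref{rigid} this gives finitely
many orbits. From now on we consider only non-peripheral curves, so that $X^\circ$ is hyperbolic.

\emph{Parameter spaces.} By generic smoothness and Noetherian induction, the admissible curves of degree $d$, with their surfaces $X$ and
their functions $z,w,u,\kappa^{1/3}$, are the members of finitely many algebraic families over smooth irreducible quasi-projective bases
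$B$. Using finite covers, we arrange that the deck group acts on the family, and that the isotropic points and the points of
$X\setminus X^\circ$ form disjoint sections of constant numerical type. We also arrange that $B$ is the complement of a Cartier divisor in
a normal projective variety $\overline B$, over which $(X,X\setminus X^\circ)$ extends to a stable pointed curve \cite[2.24]{dJ} and the
isotropic sections extend.

Fix such a family. Let $\widetilde B\to B$ be the covering space of pairs $(b,\gamma)$, where $\gamma$ is an isotopy class of oriented,
essential, non-peripheral simple closed curves in $X_b^\circ$. The equations $\I_k(\gamma)=\I_k$, $k\ge0$, define a closed analytic subset
$\mathcal Y'$ of $\widetilde B$. Let $\mathcal Y\subset\mathcal Y'$ be the set where $\gamma$ is the class of a core of a cylinder, and let
$Y$ be its image in $B$. Our ovals give points of $Y$.

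\emph{The set $\mathcal Y$ is open and closed in $\mathcal Y'$.} A primitive of $\eta$ maps a neighbourhood of a core biholomorphically onto
a neighbourhood of a horizontal circle of $\mathbb C/\mathbb Z$. This persists for nearby $b$ as long as $\I_0=1$, which proves openness.

Now let a sequence in $\mathcal Y$ converge in $\mathcal Y'$. By Proposition \ref{width} the corresponding maximal cylinders have width at
least $W_0$. Their middle parts of width $W_0/2$ stay at distance at least $W_0/4$ from the conical points. They also stay away from the other
punctures, because these are at infinite distance and the cores are non-peripheral curves of length $1$. So a subsequence of these middle
parts converges. The limit is injective by Hurwitz's theorem, and it is a cylinder in the required class.

We also note that, by the Schwarz lemma, the hyperbolic length $\ell_\gamma$ of $\gamma$ in $X_b^\circ$ satisfies
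\begin{equation}\label{length}
\ell_\gamma\le\pi/W_0\qquad\text{on }\mathcal Y .
\end{equation}

\emph{The set $Y$ is algebraic.} Let $U$ be a small neighbourhood of a point $b_0\in\overline B$, and let $(b,\gamma)\in\mathcal Y$ with
$b\in U$. By \eqref{length} and the collar lemma, the geodesic in the class $\gamma$ is a vanishing cycle, or it avoids the collars of the
vanishing cycles and the cusps. Outside these regions the hyperbolic metrics converge as $b\to b_0$. Hence $\gamma$ is obtained by transport
from one of finitely many closed curves in the smooth part of the fibre over $b_0$. We choose these curves disjoint from all the sections.

The forms $\eta_k$ are rational on the family, and they are regular over $B$ away from the sections. So their integrals along each transported
curve are meromorphic on $U$, with poles only in $\overline B\setminus B$. The equations $\I_k(\gamma)=\I_k$ for this curve therefore define the
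trace on $U\cap B$ of an analytic subset of $U$. By the previous step, the part of this trace that corresponds to $\mathcal Y$ is a union of
irreducible components. Thus $Y$ is closed in $B$, and its closure in $\overline B$ is analytic. By Chow's theorem, $Y$ is algebraic.

\emph{Each irreducible component of $Y$ lies in one orbit.} Let $S$ be the normalization of an irreducible algebraic curve in $Y$. The pull-back
of $\mathcal Y$ is an analytic subset of a countable covering of $S$, and it maps onto $S$. So it contains a connected component $S'$ of this
covering. By \eqref{length} the covering $S'\to S$ is finite, so $S'$ is a compact Riemann surface minus a finite set.

Geodesic length is a strictly plurisubharmonic function on Teichm\"uller space \cite{Wol}. Hence $\ell_\gamma$ is subharmonic on $S'$. It is
bounded by \eqref{length}, so it is constant. By strictness, the local classifying maps from $S'$ to Teichm\"uller space are constant. The surfaces
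$X_b^\circ$ can therefore be identified, locally and holomorphically in $b\in S'$, with a fixed surface $X^\circ$.

Under this identification $\eta$ has a fixed divisor and a fixed period, so it is fixed. The deck group varies continuously in the finite group
$\operatorname{Aut}(X^\circ)$, so it is fixed too. Its ramification points in $X^\circ$ are the isotropic points, so $\operatorname{div}u$ is
fixed. By \eqref{rigid}, the orbit of $\C_b$ is locally constant on $S'$, hence constant.

Any two points of an irreducible component of $Y$ lie on an irreducible curve in $Y$. Since there are finitely many components and finitely many
families, Theorem \ref{main} follows. \qed

\appendix
\section{Non-integrability of the three models}\label{app}
Consider a model of Lemma \ref{cone}, and write it as $s'=g(s)$. By \eqref{inner} we have $\mu/g(s)=\mu/s+1+O(s^2)$. So the parabolic germ $g$ has
Fatou coordinates
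$$\phi(s)=\lim_{n\to\infty}\Big(\frac\mu{g^n(s)}-n\Big),\qquad
\phi^-(s)=\lim_{n\to\infty}\Big(\frac\mu{g^{-n}(s)}+n\Big),$$
univalent on an attracting and on a repelling petal. Both petals contain the small nonzero imaginary numbers. The germ $g$ is real and
$g^{-1}(s)=-g(-s)$, so
\begin{equation}\label{sym}
\phi^-(s)=-\overline{\phi(-\bar s)}.
\end{equation}

For $|\Im\tau|$ large, the model has a solution $(x_n)$ with $x_n=\tau+n+O(1/n)$ and $x_{n+1}-x_n=1+O(n^{-2})$ as $n\to-\infty$. Its existence follows
from the estimates in the proof of Lemma \ref{pass}. It is unique, because $s=\mu\log(x_1/x_0)$ satisfies $\phi^-(s)=\tau+1/2$. As $n\to+\infty$,
$$x_n=(1+k^\infty)(\tau'+n)+O(1/n),\qquad x_{n+1}-x_n=1+k^\infty+O(n^{-2}),$$
and $\phi(s)=\tau'+1/2$. The functions $k^\infty(\tau)$ and $\tau'-\tau$ are holomorphic, have period $1$, and tend to $0$ as $|\Im\tau|\to\infty$.

\begin{prop}\label{model}
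For each of the models {\rm(A)}, {\rm(B)}, {\rm(C)}, the function $k^\infty$ does not vanish identically in either half-plane.
\end{prop}
\begin{proof}
Complex conjugation exchanges the two half-planes, so we treat the lower one. Suppose that $k^\infty\equiv0$. By \eqref{inner} and scaling, the model
preserves $y\,U(0,y/\theta)\,d\theta\wedge dy$. Evaluate this form on the two-parameter family of solutions $\omega x_n(\tau)$, and let
$n\to\pm\infty$. We get $\omega^2d\tau\wedge d\omega=\omega^2d\tau'\wedge d\omega$. So $\tau'-\tau$ is constant, hence zero. By \eqref{sym},
\begin{equation}\label{imag}
\Re\phi(it)=0\qquad\text{for small }t>0 .
\end{equation}
We shall continue $\phi$ along the segment $\Sigma=\{it:0<t<2\pi/c\}$ and obtain a contradiction at its end.

\emph{Estimates on a half-strip.} Put $\beta=\pi-\pi/c$, $D=\{\Re s>0,\ |\Im s|<2\pi/c\}$ and
$$\mathcal L(s)=\log S_c(-s)=\log(1-e^{-cs})-\log(1-e^{-s})-\log c .$$
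On $\Sigma$ we have
$$\mathcal L(it)=\log\frac{\sin(ct/2)}{c\sin(t/2)}-\frac{i(c-1)t}2,$$
so $\Re\mathcal L<0$ and $-\beta<\Im\mathcal L<0$. On the top side of $D$, the number $1-e^{-cs}$ is positive and at most $c(1-e^{-\Re s})$, so
$\Re\mathcal L\le0$. There $\Im\mathcal L=-\arg(1-e^{-s})$ lies between $0$ and $\pi/2-\beta$. On the positive axis $\mathcal L$ is real. By the maximum
principle, $\Re\mathcal L<0$ in $D$, and $\Im\mathcal L>-\beta$ in the upper half of $D$.

\emph{Models {\rm(A)} and {\rm(B)}.} Put $\Lambda(s)=\log S_c(s)=(c-1)s+\mathcal L(s)$ and $\Pi=\{\Re\zeta>0,\ |\Im\zeta|<\beta\}$. On the vertical side of
$D$ we have $\Re\Lambda\le0$. On the horizontal sides $|\Im\Lambda|\ge\min(2\beta,\beta+\pi/2)>\beta$. At infinity $\Lambda=(c-1)s-\log c+o(1)$. So
$\Lambda$ is a proper map of degree one from $D_0=D\cap\Lambda^{-1}(\Pi)$ onto $\Pi$, and it preserves the sign of the imaginary part.

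For $s\in D_0$ with $\Im s\ge0$ we get $-\beta<\Im\mathcal L(s)\le\Im\Lambda(s)<\beta$. Thus $-\mathcal L$ maps $D_0\cup\Sigma$ into $\Pi$. So does
$\log(2-e^{\mathcal L})$, because $|2-v|>1$ and $|\arg(2-v)|\le|\arg v|$ for $0<|v|<1$. The formulas
$$g=\Lambda^{-1}\big(\log(2-e^{\mathcal L})\big)\ \text{ in case (A)},\qquad g=\Lambda^{-1}(-\mathcal L)\ \text{ in case (B)}$$
therefore continue $g$ to a holomorphic map from $D_0\cup\Sigma$ to $D_0$. The orbits of small positive numbers tend to $0$, so all orbits in $D_0$ tend to
$0$, by normality. Hence $\phi$ extends to $D_0\cup\Sigma$ through the relation $\phi\circ g=\phi+1$, and \eqref{imag} holds on all of $\Sigma$. On the
positive axis $g'>0$, so $\phi$ is real there and $\phi'\ne0$.

Let $s\to2\pi i/c$ along $\Sigma$. In case (A), $v=e^{\mathcal L(s)}$ tends to $0$, its argument tends to $-\beta$, and $g(s)=S_c^{-1}(2-v)$. In case (B),
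$\Re g(s)\to+\infty$ and $\Im g(s)\to\beta/(c-1)=\pi/c$. Then $v=cS_c(-g(s))-1\sim e^{-g(s)}$ tends to $0$, its argument tends to $-\pi/c$, and
$g^2(s)=S_c^{-1}(c/(1+v))$.

In both cases $\phi(s)=\Psi(v)$, where $\Psi$ is a real analytic germ with $\Psi'(0)\ne0$. The identity $\Re\Psi(v)=0$ forces the limit of $\arg v$ to be
$-\pi/2$. This means $c=2$, which is excluded.

\emph{Model {\rm(C)}.} Now put $\Lambda(s)=cs+\mathcal L(s)$ and $\Pi=\{\Re\zeta>0,\ |\Im\zeta|<\pi+\pi/c\}$. The recurrence is
$\Lambda(s')=s-\mathcal L(s)$. On the horizontal sides of $D$ we have $|\Im\Lambda|\ge\min(2\pi,3\pi/2+\pi/c)>\pi+\pi/c$. As before, $\Lambda$ maps a domain
$D_0\subset D$ biholomorphically onto $\Pi$, and the closure of $D_0$ avoids the open horizontal sides. The boundary values of $\mathcal L$ show that
$s-\mathcal L(s)$ maps $D\cup\Sigma$ into $\Pi$. So $g$ continues to a map from $D\cup\Sigma$ to $D_0$, the function $\phi$ extends to $D\cup\Sigma$, and
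\eqref{imag} holds on $\Sigma$.

As $s\to2\pi i/c$ along $\Sigma$, we have $\Re g(s)\to+\infty$. For large $\Re s$ we have $g(s)=s/c+O(1)$. So the orbit of $s$ reaches a fixed compact subset
of $D$ after a number $n$ of steps that tends to infinity. Then $\phi(s)=-n+O(1)$, which contradicts $\Re\phi(s)=0$.
\end{proof}

\end{document}
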